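\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{thm}{\bf Theorem}
\newtheorem{prop}[thm]{\bf Proposition}
\newtheorem{cor}[thm]{\bf Corollary}
\newtheorem{lem}[thm]{\bf Lemma}
\numberwithin{equation}{section}
\def\qed{\phantom{a}{\itshape Q.E.D.}}
\def\proof{{\noindent\itshape Proof.\ \ }}
\def\ve{\varepsilon}
\def\half{{\frac12}}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\cP{\mathcal P}
\def\cN{\mathcal N}
\def\fd{\mathfrak d}
\def\fe{\mathfrak e}

\title{Zeros of Eisenstein series away from Heegner points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pseudo-Laplacian can be attached to any point $z$ of the modular curve, and
its eigenvalues above $1/4$ come from zeros of $s\mapsto E_s(z)$. We determine,
unconditionally, how those zeros are distributed off the critical line when $z$
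is not too well approximated by Heegner points. This covers every algebraic
point other than the Heegner points, and almost every point. The number of
zeros with $T<\Im s\le 2T$ and $\Re s>\half+\delta$ is asymptotic to
$T/(4\pi\delta)$, in the whole range $\delta\to0$, $\delta\log T\to\infty$. On
each such scale the zeros converge in law to the determinantal process of the
Bergman kernel. The main step is a bound for multiplicative relations among the
values of an irrational binary quadratic form, uniform in the form.
\end{abstract}

{\parindent=0pt
1. Introduction

2. Mean values of Eisenstein series

3. Multiplicative relations among values of a quadratic form

4. Gaussian limits

5. Counting zeros

References
}

\section{Introduction}

Here is an instance of theorem \ref{count}. The series
$\sum'(\sqrt2\,m^2+n^2)^{-s}$ has a functional equation of the same shape as
that of the zeta function of a complex quadratic field. Like that function, it
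has $\frac T\pi\log T+O(T)$ zeros with $T<\Im s\le2T$. We prove that, for large
$A$, a fraction about $1/(2A)$ of these lie farther than $A/\log T$ from the
critical line. Nevertheless, they are not scattered independently. They repel
one another, according to a law from random matrix theory, and their local
statistics can be determined with no unproved hypothesis.

The series is, up to elementary factors and $\zeta(2s)$, the Eisenstein series
$E_s(z)$ for $SL_2(\mathbb Z)$ at $z=i\,2^{1/4}$. The zeros of such functions are
the subject of the spectral construction of Colin de Verdi\`ere \cite{CdV}, made
rigorous by Bombieri and Garrett \cite{BG}. One restricts the Laplacian, on the
non-cuspidal spectrum, to functions vanishing at $z$, and takes the Friedrichs
extension. Any eigenvalue $s(1-s)>\frac14$ of this operator satisfies
$E_s(z)=0$. At a {\it Heegner point}, by which we mean any $z$ quadratic over
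$\mathbb Q$, the function $\zeta(2s)E_s(z)$ is a combination of Hecke
$L$-functions, which explains the interest of the construction. But the
construction uses nothing about Heegner points: the bound
$E_{\half+it}(z)\ll t^{\frac13+\ve}$ of \cite{Bl} makes it available at every
$z$. Compare \cite[5.8]{BG} and \cite{Ta}. To know what such an operator could
prove about zeros, for instance the asymptotic Riemann Hypothesis considered in
\cite[6.7]{BG}, one should know where the zeros of $E_s(z)$ are for general $z$.

At Heegner points a good deal is known. Bombieri and Hejhal \cite{BH} showed that
almost all zeros are on the critical line, assuming the Riemann Hypothesis and a
weak spacing hypothesis for the $L$-functions involved. Unconditionally, a
positive proportion are \cite{Re}. For recent progress in degree one, see
\cite{AF} and \cite{La}. For class number greater than one, zeros off the line
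have been counted at fixed distance from it \cite{Lee1}, and at distance a small
negative power of $\log T$ \cite{Lee2}, \cite{LL}. All of this rests on Euler
products. At other points there are none. There one has Stark's theorem on low
zeros \cite{St}, zeros in $\Re s>1$ for almost every $z$ \cite{SS}, and numerical
studies such as \cite{BST}. We know of no earlier asymptotic formula for zeros
near the critical line at any such point.

Put $a=|z|^2$ and $b=2\Re z$, so that $z$ is a Heegner point exactly when $a$ and
$b$ are both rational. Call $z$ {\it Diophantine} if, for some $K$,
\begin{equation}\label{dioph}
\max\Big(\Big|a-\frac{p_1}r\Big|,\ \Big|b-\frac{p_2}r\Big|\Big)\ \ge\ r^{-K}
\qquad\text{for all integers $p_1$, $p_2$ and $r\ge2$.}
\end{equation}
Almost every $z$ is Diophantine. By Liouville's inequality, so is every algebraic
$z$ that is not a Heegner point. Let $\cN(\sigma,T)$ be the number of zeros
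$\rho=\beta+i\gamma$ of $E_s(z)$ with $\beta>\sigma$ and $T<\gamma\le2T$, counted
with multiplicity. Call a sequence of pairs $(T,\delta)$ {\it admissible} if
\[
\delta\to0\qquad\text{and}\qquad\delta\log T\to\infty .
\]
Thus, $\delta$ is any small scale that is large compared to the mean spacing of
the zeros.

\begin{thm}\label{count}
Let $z$ be Diophantine. Along every admissible sequence,
\[
\cN\Big(\half+\delta,\,T\Big)\ \sim\ \frac{T}{4\pi\delta}.
\]
\end{thm}

\begin{thm}\label{dpp}
Let $z$ be Diophantine, and let $t$ be uniformly distributed in $[T,2T]$. Along
every admissible sequence, the point process
\[
\Big\{\frac{\rho-\half-it}{\delta}\ :\ E_\rho(z)=0,\ \Re\rho>\half\Big\}
\]
on the half-plane $\Re w>0$ converges in law to the determinantal process whose
$n$-point correlation functions are
\[
\det\Big(\frac1{\pi\,(w_i+\overline{w_j})^2}\Big)_{1\le i,j\le n}.
\]
\end{thm}

The limit does not depend on $z$ or on the scale, and is invariant under the
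conformal group of the half-plane. After a conformal map to the disc, it is also
the limit law for the eigenvalues of a large random unitary matrix with one row
and column deleted \cite{ZS}, a standard model for resonances of a system with
one open channel.

\begin{cor}\label{fraction}
Let $z$ be Diophantine and $\ve>0$. For each sufficiently large $A$, and then all
large $T$, the fraction of zeros with $T<\gamma\le2T$ that satisfy
$|\beta-\half|>A/\log T$ lies between $(1-\ve)/(2A)$ and $(1+\ve)/(2A)$.
\end{cor}

In particular, the asymptotic Riemann Hypothesis for $E_s(z)$ is false at every
algebraic point that is not a Heegner point. No self-adjoint operator can have
$\rho(1-\rho)$ as an eigenvalue for almost all of those zeros.

\begin{cor}\label{distances}
For Diophantine $z$,
\[
\sum_{T<\gamma\le2T,\ \beta>\half}\Big(\beta-\half\Big)
\;=\;\frac T{4\pi}\log\log T+O(T).
\]
\end{cor}

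The proof shows that, on the scale $\delta$, the Eisenstein series converges in
law to a random multiple of a Gaussian analytic function, whose zeros were shown
to be determinantal by Peres and Vir\'ag \cite{PV}. For Dirichlet series with
independent random coefficients such a limit was obtained in \cite{BDIM}. Here
the only randomness is in $t$. A theorem of Eskin, Margulis and Mozes \cite{EMM}
reduces matters to short sums. The moments of these are governed by approximate
relations
\[
Q(v_1)\cdots Q(v_k)\ \approx\ Q(u_1)\cdots Q(u_k)
\]
among values of the quadratic form $Q$ attached to $z$. Condition \eqref{dioph}
allows $z$ to be algebraic, or extremely close to algebraic points, so such
relations cannot be excluded. Instead, we make them exact by moving $z$ to an
algebraic point of large but controlled height. Then we show that non-trivial
exact relations are scarce, uniformly in that point (theorem \ref{paucity}). For
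values of a fixed polynomial in one variable, results of this kind are in
\cite{HSW} and \cite{WX}. Our reduction of higher moments to the norm of one
matrix is modelled on the contraction estimates for Wiener chaos in \cite{NP}.
Finally, convergence in law does not by itself count zeros, because rare
intervals might contain many. Section \ref{counting} rules this out.

\section{Mean values of Eisenstein series}

\subsection{Notation}

Fix a Diophantine point $z$. Implied constants may depend on $z$, and on any test
functions and parameters that are held fixed. For $v=(m,n)\in\mathbb Z^2$ let
\[
Q(v)=\frac{|mz+n|^2}{\Im z}=\frac{am^2+bmn+n^2}{\Im z}\ \asymp\ |v|^2 .
\]
Let $\cP$ be the set of primitive vectors modulo $\pm1$. The number of $v\in\cP$
with $Q(v)\le X$ is asymptotic to $3X/\pi$. For $\Re s>1$,
\[
E_s=E_s(z)=\sum_{v\in\cP}Q(v)^{-s},\qquad
Z(s)=\zeta(2s)E_s=\half\sum_{v\ne0}Q(v)^{-s}.
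\]
The Epstein zeta function $Z$ is holomorphic except for a simple pole at $s=1$,
and has polynomial growth in vertical strips. The function
$\pi^{-s}\Gamma(s)Z(s)$ is invariant under $s\to1-s$, and $Z$ has
$\frac T\pi\log T+O(T)$ zeros with $T<\gamma\le2T$. In $\Re s\ge\half$ the
function $E_s$ has polynomial growth, and the same non-real zeros as $Z$. In
corollary \ref{fraction}, zeros to the left of the line are understood as zeros
of $Z$.

The symbols $\E$ and $\Pr$ refer to $t$ uniformly distributed in $[T,2T]$,
together with any auxiliary independent random variables. Upper bounds for such
averages extend at once to ranges like $[T/4,4T]$.

\subsection{Mean squares}

The form $Q(v)-Q(u)$ has signature $(2,2)$, and \eqref{dioph} implies that it is
not {\it extremely well approximable} in the sense of \cite{EMM}. For such a
form, theorem 1.3 of \cite{EMM} shows that the number of integer points in a ball
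of radius $R$ at which the value lies in a fixed interval is asymptotic to a
constant times $R^2$, apart from points on the rational isotropic planes. There
are at most four such planes. We use only the resulting upper bound:

\begin{thm}[Eskin, Margulis, Mozes]\label{emm}
The number of pairs $v,u\in\mathbb Z^2$ with $Q(v),Q(u)\le X$ and
$|Q(v)-Q(u)|\le1$ is $O(X)$, for $X\ge1$.
\end{thm}

\begin{lem}\label{meansquare}
Let $X$ run over powers of $2$ with $X\gg1$, and suppose $|c(v)|\le c_X$ when
$X\le Q(v)<2X$. If the series converges absolutely, then
\[
\E\,\Big|\sum_{v\ne0}c(v)Q(v)^{-it}\Big|^2\ \ll\ \sum_Xc_X^2\,X\,(1+X/T).
\]
\end{lem}

\proof Majorize the indicator of $[T,2T]$ by a non-negative function of integral
$O(T)$ whose Fourier transform is supported in $[-1/T,1/T]$. Only pairs with
$Q(v)\asymp Q(u)\asymp X$ and $Q(v)-Q(u)\ll X/T$ survive. Let $n_j$ be the number
of values of $Q$ in $[j,j+1)$. Theorem \ref{emm} gives $\sum_{j\le X}n_j^2\ll X$,
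so there are $O(X(1+X/T))$ such pairs. \qed

\begin{lem}\label{firstmoment}
Uniformly for $0<\delta\le\frac18$, we have
$\E\,|E_{\half+\delta+it}|\ll\delta^{-1/2}$.
\end{lem}

\proof Let $s=\half+\delta+it$. The approximate functional equation
(\cite[theorem 5.3]{IK}, \cite[section 2]{Bl}) is
\[
2Z(s)=\sum_{v\ne0}\frac{V_s(Q(v))}{Q(v)^s}
+\pi^{2s-1}\frac{\Gamma(1-s)}{\Gamma(s)}
\sum_{v\ne0}\frac{V_{1-s}(Q(v))}{Q(v)^{1-s}}+O(1),
\]
where
\[
V_s(x)=\frac1{2\pi i}\int_{(2)}\frac{\Gamma(s+w)}{\Gamma(s)}\,
(\pi x)^{-w}e^{w^2}\,\frac{dw}w .
\]
For the terms with $Q(v)\le T$, move the contour to $\Re w=-\frac14$, picking up
the residue $1$. By Stirling's formula and Minkowski's inequality, we may then
replace $V_s$ and $V_{1-s}$ by weights that are independent of $t$ and are
$O(\min(1,T/Q(v))^2)$. By lemma \ref{meansquare}, the first sum has mean square
$O(1/\delta)$ and the second $O(T^{2\delta}/\delta)$. The factor in front of the
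second is $O(T^{-2\delta})$. Thus, $\E|Z(s)|^2\ll1/\delta$.

By Perron's formula and the Vinogradov--Korobov zero-free region,
$1/\zeta(2s)=\sum_{n\le\sqrt T}\mu(n)n^{-2s}+O(1)$, so that
$\E|\zeta(2s)|^{-2}\ll1$. Apply the Cauchy--Schwarz inequality. \qed

\subsection{Reduction to short sums}

From now on $(T,\delta)$ runs over an admissible sequence. Put
\[
X_t(w)=\delta^{1/2}E_{\half+it+\delta w},\qquad
D_t(g)=\delta^{1/2}\sum_{v\in\cP}g\big(\delta\log Q(v)\big)\,Q(v)^{-\half-it},
\]
and $\widetilde g(w)=\int_{\mathbb R}g(x)e^{wx}\,dx$. By lemma \ref{firstmoment},
$\E|X_t(w)|\ll1$ for $\Re w$ in a compact subset of $(0,\infty)$ and
$|\Im w|\le T/(4\delta)$.

\begin{lem}\label{short}
{\rm(i)} For fixed $g\in C_c^\infty(\mathbb R)$, uniformly for $t\asymp T$,
\[
D_t(g)=\frac1{2\pi}\int_{\mathbb R}\widetilde g(1+iy)\,X_t(1+iy)\,dy+O(1/T).
\]
{\rm(ii)} Given $\Re w>0$ and $\ve>0$, there is $g\in C_c^\infty(0,\infty)$ with
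\[
\int_0^\infty|g(x)-e^{-wx}|^2\,dx\le\ve
\qquad\text{and}\qquad
\limsup\ \E\,|X_t(w)-D_t(g)|\le\ve .
\]
\end{lem}

\proof By Laplace inversion,
$D_t(g)=\frac1{2\pi i}\int_{(1/\delta)}\widetilde g(w')X_t(w')\,dw'$. For (i),
move to $\Re w'=1$. The pole of the Eisenstein series is at height $t/\delta$.
Its residue is $O(1/T)$, since $\widetilde g$ decreases rapidly on vertical lines
and $e^{O(1/\delta)}=T^{o(1)}$.

For (ii), let $\chi$ be smooth and decreasing, equal to $1$ on $(-\infty,0]$ and
to $0$ on $[1,\infty)$. Let $g_A(x)=e^{-wx}\chi(x-A)$. For $\Re w'>\Re w$,
\[
\widetilde g_A(w')=-\frac{e^{A(w'-w)}}{w'-w}\int_0^1\chi'(x)e^{(w'-w)x}\,dx .
\]
Use the same inversion formula, and move to $\Re w'=\half\Re w$. The residue at
$w'=w$ is $X_t(w)$, so
\[
\E|X_t(w)-D_t(g_A)|\ll e^{-A\Re w/2}+o(1).
\]
Here the range $|\Im w'|>T/(4\delta)$ is negligible, by polynomial growth.
Finally take $g(x)=g_A(x)\,(1-\chi(x/\eta-1))$. By lemma \ref{meansquare},
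$\E|D_t(g_A-g)|^2\ll\eta+\delta$. Choose $A$ large and $\eta$ small. \qed

\section{Multiplicative relations among values of a quadratic form}
\label{relations}

\subsection{Irrational forms over number fields}\label{setting}

In this section $N\to\infty$, and $q$ is a real positive-definite binary form,
{\it allowed to vary with $N$}. We assume that its coefficients are integers of a
number field of bounded degree, that all their conjugates are $N^{O(1)}$, and
that $q$ is not proportional to a rational form.

Fix an embedding $\lambda\mapsto\lambda'$ of the field for which the conjugate
form $q'$ is not proportional to $q$. It has non-zero discriminant. The quotient
$\phi=q'/q$ is a non-constant rational function on $\mathbb P^1$, of degree at
most $2$. We use three elementary facts.

\begin{itemize}
\item[(a)] An integral ideal of norm $N^{O(1)}$ has $N^{o(1)}$ divisors.
\item[(b)] A fractional ideal has $N^{o(1)}$ generators with all conjugates
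between $N^{-O(1)}$ and $N^{O(1)}$ in absolute value. Indeed, in bounded degree
there are boundedly many roots of unity, and the points of the logarithmic
lattice of units are uniformly separated.
\item[(c)] At most two $v\in\cP$ have a given value $q(v)$, because this value
determines $\phi(v)$. So, by (b), $N^{o(1)}$ vectors $v\in\cP$ with $|v|\ll N$
give the same ideal $(q(v))$.
\end{itemize}

There is one source of relations that is not negligible.

\begin{lem}\label{reflection}
Let a definite form $q$ be proportional to $a_0m^2+b_0mn+n^2$, with
$(a_0,b_0)\notin\mathbb Q^2$. If $Ba_0-Ab_0-C=0$ with coprime integers $A,B,C$,
then
\[
\tau=\begin{pmatrix}A&B\\C&-A\end{pmatrix}
\quad\text{satisfies}\quad
\tau^2=d,\quad q\circ\tau=d\,q,\quad\text{where } d=A^2+BC>0 .
\]
Up to sign there is at most one such relation. Any invertible rational matrix
that multiplies $q$ by a constant is a scalar, or a multiple of such a $\tau$.
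\end{lem}

\proof Let $G$ be the matrix of $q$. The relation says that $G\tau$ is symmetric.
So $\tau^{\top}G\tau=G\tau^2=dG$, and $d>0$ because $G$ is definite. Two
independent relations would make $a_0$ and $b_0$ rational. A similitude of
negative determinant is a multiple of a $q$-orthogonal reflection, so has trace
zero and is self-adjoint for $G$. A non-scalar similitude $\tau_1$ of positive
determinant has the isotropic lines of $q$ as its eigenlines. Then $q$ is
proportional to $\det(v,\tau_1v)$, so $\tau_1$ cannot be rational. \qed

For $v\in\cP$, let $v^*\in\cP$ be the primitive vector on the line through
$\tau v$. If there is no $\tau$, let $v^*=v$. Write $u\sim v$ when
$u\in\{v,v^*\}$. This is an equivalence relation. Call
$(v_1,\dots,v_k;u_1,\dots,u_k)$ {\it matched} if there is a permutation $\pi$ with
$u_{\pi(i)}\sim v_i$ for all $i$. Fix $0<\eta<1$, and put
\[
\cP_N=\{v\in\cP:\ N^\eta\le|v|\le N\}.
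\]

\begin{thm}\label{paucity}
Fix $k\ge1$. The sum of $\prod_i|v_i|^{-1}|u_i|^{-1}$ over the unmatched
solutions in $\cP_N$ of
\begin{equation}\label{relation}
q(v_1)\cdots q(v_k)=q(u_1)\cdots q(u_k)
\end{equation}
is at most $N^{-\eta/(12k)+o(1)}$.
\end{thm}

The rest of this section is the proof.

\subsection{Pairs with a given ratio}

By theorem 5 of Heath-Brown \cite{HB}, an irreducible curve of degree $e$ in
$\mathbb P^3$, whether or not defined over $\mathbb Q$, has
$O_{e,\ve}(M^{2/e+\ve})$ rational points of height at most $M$. The constant does
not otherwise depend on the curve.

Let $\mu_1,\mu_2$ be the roots of ${\rm disc}(\mu q+q')=0$. They are non-zero. Put
$\mathcal E=\{1,\ \mu_1/\mu_2,\ \mu_2/\mu_1\}$.

\begin{lem}\label{curves}
Given $\lambda\ne0$ in the field, consider the pairs $v,u\in\cP$ with
$|v|,|u|\le M$ and $q(v)=\lambda q(u)$. Uniformly in $q$ and $\lambda$,

{\rm(i)} the number of pairs with $u\not\sim v$ is $O_\ve(M^{1+\ve})$;

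{\rm(ii)} if $\lambda'/\lambda\notin\mathcal E$, the number of all pairs is
$O_\ve(M^{2/3+\ve})$.
\end{lem}

\proof The pairs give distinct rational points on the intersection of the
quadrics $q(v)=\lambda q(u)$ and $q'(v)=\lambda'q'(u)$ in $\mathbb P^3$. These are
smooth and distinct, so meet in a curve of degree at most $4$. By Heath-Brown's
theorem it is enough to examine lines and conics on that curve.

A line with two rational points is parametrized by $(v,u)=(A_1x,A_2x)$, with
rational matrices $A_1,A_2$. Since $q$ is definite, these have the same real
kernel, so both are invertible. Then $A_2A_1^{-1}$ is a rational similitude of
$q$. By lemma \ref{reflection}, $u\sim v$ at each of the pairs on the line, and
$\lambda$ is rational, so that $\lambda'/\lambda=1$. This proves (i).

If the curve contains a conic, then some quadric of the pencil contains the plane
of the conic, and has rank at most $2$. With $c=\lambda'/\lambda$, the members of
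the pencil are
\[
(\alpha_1q+\alpha_2q')(v)-\lambda\,(\alpha_1q+c\,\alpha_2q')(u).
\]
Neither binary form here is zero, so both must be degenerate. Then
$\alpha_1/\alpha_2$ and $\alpha_1/(c\alpha_2)$ belong to $\{\mu_1,\mu_2\}$, and
$c\in\mathcal E$. This proves (ii). \qed

\subsection{Common and rare ideals}

Put $\kappa=\eta/(6k)$. Let $M$ run over the numbers $2^jN^\eta\le N$ with $j\ge0$,
and let $\cP(M)$ be the set of $v\in\cP$ with $M\le|v|<2M$. Call an integral
ideal {\it common} if, for some $M$, it divides $q(v)$ for more than
$M^2N^{-\kappa}$ vectors $v\in\cP(M)$. Otherwise call it {\it rare}. The unit
ideal is common, and divisors of common ideals are common. By (a), there are at
most $M^2N^{o(1)}$ pairs $(v,\fd)$ with $v\in\cP(M)$ and $\fd\mid q(v)$. Hence
\begin{equation}\label{common}
\#\{\text{common ideals}\}\le N^{\kappa+o(1)} .
\end{equation}

\begin{lem}\label{matrix}
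The matrix indexed by pairs of rare ideals, with entries
\[
\mathbf B(\fd,\fe)=\#\{v\in\cP(M):\ (q(v))=\fd\fe\},
\]
has operator norm at most $MN^{-\kappa/2+o(1)}$.
\end{lem}

\proof The matrix is symmetric. Each row sum is at most $M^2N^{-\kappa}$, and the
sum of all entries is at most $M^2N^{o(1)}$. Call a row or column heavy if its
sum exceeds $M^{5/6}$. By Schur's test, the submatrix outside the heavy rows and
columns has norm at most $M^{5/6}\le MN^{-\kappa}$. The entries are non-negative,
so by symmetry it remains to bound the submatrix $\mathbf B_1$ of heavy rows.
There are at most $M^{7/6}N^{o(1)}$ of these.

The $(\fd,\fd_1)$ entry of $\mathbf B_1\mathbf B_1^{\top}$ is at most the number
of pairs $v,u\in\cP(M)$ with $\fd\mid q(v)$ and
$(q(v))\,\fd^{-1}=(q(u))\,\fd_1^{-1}$. For such a pair, $\lambda=q(v)/q(u)$
generates $\fd\fd_1^{-1}$, so by (b) it takes $N^{o(1)}$ values. Also
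$\lambda'/\lambda=\phi(v)/\phi(u)$.

Pairs with $\phi(v)/\phi(u)\notin\mathcal E$ contribute at most $M^{2/3}N^{o(1)}$
to each entry, by lemma \ref{curves}(ii). For the other pairs, each $v$ allows at
most six $u$, and then $\fd_1$ is determined by $\fd$. Since $\fd$ is rare, these
pairs contribute at most $6M^2N^{-\kappa}$ to the whole row. So the row sums of
$\mathbf B_1\mathbf B_1^{\top}$ are at most
\[
M^{11/6}N^{o(1)}+6M^2N^{-\kappa}\ \le\ M^2N^{-\kappa+o(1)},
\]
and Schur's test finishes the proof. \qed

\subsection{Proof of theorem \ref{paucity}}

At the cost of a power of $\log N$, restrict to $v_i\in\cP(M_i)$ and
$u_j\in\cP(M_j')$. Put $\Pi=\prod_iM_iM_i'$. We show that there are at most
$\Pi N^{-\kappa/2+o(1)}$ unmatched solutions.

By unique factorization, for each solution of \eqref{relation} we can choose a
$k$-by-$k$ array of integral ideals with
\[
(q(v_i))=\prod_j\fd_{ij},\qquad (q(u_j))=\prod_i\fd_{ij}.
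\]
Let $f_i$ be the function of the $i$-th row that counts the $v\in\cP(M_i)$ with
$(q(v))=\prod_j\fd_{ij}$. Let $g_j$ be the corresponding function of the $j$-th
column. By (a) and (c),
\[
\|f_i\|_2\le M_iN^{o(1)},\qquad\|g_j\|_2\le M_j'N^{o(1)} .
\]
The number of solutions with a given array is at most $\prod f_i\prod g_j$, and
by the Cauchy--Schwarz inequality
\begin{equation}\label{cs}
\sum_{\rm arrays}\ \prod_if_i\prod_jg_j\ \le\ \prod_i\|f_i\|_2\prod_j\|g_j\|_2 .
\end{equation}
We improve on this in each of three cases.

{\it First, suppose that some row or column splits into two parts whose products
are both rare.} Say it is the first row, split according to $j\in J$ or
$j\notin J$. Let $f_1^\circ$ be the restriction of $f_1$ to such rows, and regard
it as a matrix indexed by the two parts. By (a) and lemma \ref{matrix}, its
operator norm is at most $M_1N^{-\kappa/2+o(1)}$. Fix all other rows, and sum
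over the first. The product $\prod_jg_j$ is a function of the part $J$ times a
function of its complement, so
\[
\sum_{\fd_{11},\dots,\fd_{1k}}f_1^\circ\prod_jg_j
\ \le\ M_1N^{-\kappa/2+o(1)}\prod_j\Big(\sum_{\fd_{1j}}g_j^2\Big)^{1/2}.
\]
Multiply by $\prod_{i\ge2}f_i$, and apply the Cauchy--Schwarz inequality in the
other rows. The result is at most $\Pi N^{-\kappa/2+o(1)}$.

{\it Second, suppose that some row or column consists of common ideals.} Say it
is the first row. By \eqref{common} and (c), the restriction of $f_1$ to such
rows has $\ell^2$ norm at most $N^{k\kappa/2+o(1)}$. Since $M_1\ge N^\eta$,
inequality \eqref{cs} gives at most $\Pi N^{-11\eta/12+o(1)}$ solutions.

{\it Third, suppose neither.} Then each row and each column has a rare entry, and
the product of its other entries is common. In particular, those other entries
are common. So the rare entries are the $\fd_{i,\pi(i)}$ for some permutation
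$\pi$. Each ratio $q(v_i)/q(u_{\pi(i)})$ generates a quotient of two common
ideals. By \eqref{common} and (b), it lies in a fixed set of at most
$N^{2\kappa+o(1)}$ numbers.

Fix $\pi$ and these $k$ ratios. By (c), the number of pairs in
$\cP(M)\times\cP(M')$ with a given ratio is $O(\min(M,M')^2)$, which is $O(MM')$.
Since the solution is unmatched, $u_{\pi(i)}\not\sim v_i$ for some $i$. For this
$i$, lemma \ref{curves}(i) improves the count to
\[
\min\big(\min(M,M')^2,\ \max(M,M')\big)\,N^{o(1)}
\ \le\ (MM')^{2/3}N^{o(1)}\ \le\ MM'\,N^{-2\eta/3+o(1)} .
\]
Thus, this case gives at most
$\Pi N^{2k\kappa-2\eta/3+o(1)}=\Pi N^{-\eta/3+o(1)}$ solutions. \qed

\section{Gaussian limits}

In this section all test functions are supported in a fixed interval
$[A_1,A_2]\subset(0,\infty)$. Put $N=\lceil e^{A_2/\delta}\rceil$ and
$\eta=A_1/(3A_2)$. Then the sums $D_t(g)$ run over $\cP_N$, and admissibility
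gives $N\to\infty$ and $N=T^{o(1)}$.

\subsection{Replacing $z$ by an algebraic point}

The height of an integer polynomial is its largest coefficient in absolute value.
The height of an algebraic number is that of its minimal polynomial.

\begin{lem}\label{specialize}
Fix $k$. After passing to a subsequence, there are real algebraic pairs
$(a_N,b_N)\notin\mathbb Q^2$, of bounded degree and of height $N^{O(1)}$, which
tend to $(a,b)$ and have the following property. Every integer polynomial $R$ in
two variables, of degree at most $k$ and height at most $N^{3k}$, with
$|R(a,b)|\le T^{-1/4}$, vanishes at $(a_N,b_N)$.
\end{lem}

\proof Take the ultrapower of $\mathbb R$ along a non-principal ultrafilter on the
sequence, and regard $N$ as an element of it. Let
\[
\mathcal O=\{x:|x|\le N^n\text{ for some }n\in\mathbb N\},\qquad
\mathfrak m=\{x:|x|\le N^{-n}\text{ for all }n\in\mathbb N\}.
\]
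Then $\mathbb K=\mathcal O/\mathfrak m$ is Robinson's asymptotic field, which is
real closed. Let $\mathbb F$ be the field of classes of sequences of rationals of
height $N^{O(1)}$. Let $\mathbb A$ be its algebraic closure inside the
ultrapower. It is real closed, and consists of the classes of sequences of real
algebraic numbers of bounded degree and height $N^{O(1)}$. Non-zero elements of
$\mathbb A$ lie in $\mathcal O\setminus\mathfrak m$, so
$\mathbb F\subset\mathbb A\subset\mathbb K$ as ordered fields. By \eqref{dioph},
the point $(a,b)\in\mathbb K^2$ is not in $\mathbb F^2$.

Let $W$ be the common zero set of all polynomials over $\mathbb F$ that vanish at
$(a,b)$ in $\mathbb K$, intersected with a square of side $1/N$ that contains
$(a,b)$ and has vertices in $\mathbb F^2$. This is a semialgebraic set defined
over $\mathbb F$. We claim that it has a point in
$\mathbb A^2\setminus\mathbb F^2$. If $(a,b)\in\mathbb A^2$, that point will do.
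Otherwise $W(\mathbb A)$ is infinite, since by Tarski's principle a finite
semialgebraic set acquires no new points over $\mathbb K$. So one of its two
coordinate projections contains an interval $[x_0,x_1]$ with $x_0<x_1$. Since
$\sqrt2\notin\mathbb F$, one of $x_0$, $x_1$, $x_0+(x_1-x_0)/\sqrt2$ lies outside
$\mathbb F$. This proves the claim.

Represent that point by pairs $(a_N,b_N)$. Suppose that the stated property
failed on a set of indices in the ultrafilter. The offending polynomials would
define one polynomial over $\mathbb F$. It would vanish at $(a,b)$ in
$\mathbb K$, because $T^{-1/4}\in\mathfrak m$, and would not vanish at our point
of $W$. This is impossible. So all the assertions hold on a set of indices in the
ultrafilter, and such a set is infinite. \qed

Let $q$ be $a_Nm^2+b_Nmn+n^2$ multiplied by an integer $N^{O(1)}$ that clears
denominators. It satisfies the assumptions of subsection \ref{setting}. From here
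on, $\tau$, $v^*$ and $\sim$ refer to this $q$.

\subsection{Comparison with Gaussian sums}

Let $\xi_v$ be standard complex Gaussian variables, equal for equivalent vectors,
independent for inequivalent vectors, and independent of $t$.

\begin{prop}\label{compare}
Let $c(\mathbf v,\mathbf u)$ be coefficients on $\cP_N^k\times\cP_N^k$,
independent of $t$, with $c(\mathbf v,\mathbf u)\ll\prod_i|v_i|^{-1}|u_i|^{-1}$.
Put $\Lambda=\log\prod_iQ(u_i)/Q(v_i)$. Along the subsequence of lemma
\ref{specialize},
\[
\E\sum c(\mathbf v,\mathbf u)\,e^{it\Lambda}
=\E\sum c(\mathbf v,\mathbf u)\,e^{it\Lambda}
\prod_i\xi_{v_i}\overline{\xi_{u_i}}
\ +\ O\big(N^{-\eta/(13k)}\big).
\]
\end{prop}

\proof The expectation of $\prod_i\xi_{v_i}\overline{\xi_{u_i}}$ is the number of
permutations that match the tuple. Tuples with exactly one matching contribute
equally to both sides. In a tuple with more than one, two of the $v_i$ are
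equivalent. Such tuples contribute $O(N^{-2\eta}\log^kN)$ to either side.

Unmatched tuples appear only on the left. Those with $|\Lambda|>T^{-1/2}$ have
$\E e^{it\Lambda}\ll T^{-1/2}$, and contribute $O(N^{4k}T^{-1/2})$. For the
others, the polynomial
\[
R(a,b)=\prod_i\big(\Im z\cdot Q(v_i)\big)-\prod_i\big(\Im z\cdot Q(u_i)\big)
\]
has integer coefficients of size $O(N^{2k})$, and its value is
$O(N^{2k}T^{-1/2})$. By lemma \ref{specialize} the tuple satisfies
\eqref{relation}, and theorem \ref{paucity} applies. \qed

\subsection{The covariance}

Insert the factors $\xi_v$ in $D_t(g)$ and $D_t(h)$. For fixed $t$, the resulting
Gaussian variables have covariance
\[
K_t(g,h)=\delta\sum_{u\sim v}g\big(\delta\log Q(v)\big)\,
\overline{h\big(\delta\log Q(u)\big)}\;Q(v)^{-\half-it}\,Q(u)^{-\half+it}.
\]

\begin{lem}\label{covariance}
There is a real trigonometric polynomial $\Sigma(t)\ge c_0>0$, depending only on
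$z$, such that for fixed $g,h$, uniformly in $t$,
\[
K_t(g,h)=\Sigma(t)\int_0^\infty g(x)\overline{h(x)}\,dx+o(1).
\]
\end{lem}

\proof The terms $u=v$ give $\frac3\pi\int g\overline h+o(1)$, by partial
summation. It remains to treat the terms $u=v^*\ne v$, when $\tau$ exists. Let
$e(v)$ be the greatest common divisor of the entries of $\tau v$. It divides $d$,
since $\tau^2=d$, and it depends only on $v$ modulo $d$. We have
$q(v^*)=r(v)\,q(v)$, where $r(v)=d/e(v)^2$.

Suppose first that $1,a,b$ are linearly dependent over $\mathbb Q$. By lemma
\ref{specialize} the same relation holds for $1,a_N,b_N$. So $\tau$ is fixed, and
$Q(v^*)=r(v)Q(v)$. Write $\mathbf M$ for the mean over primitive residue classes
modulo $d$. Primitive vectors are equidistributed in these classes, and at most
two satisfy $v^*=v$. So the formula holds with
\[
\Sigma(t)=\frac3\pi\big(1+\mathbf M\,r^{-\half+it}\big).
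\]
This is real, because $K_t(g,g)$ is. If $d=1$, then $\Sigma=6/\pi$. Let $d>1$.
Since $v\mapsto v^*$ is a bijection, counting the $v$ with $Q(v^*)\le X$ gives
$\mathbf Mr^{-1}=1$. The entries of $\tau$ are coprime, so $r=d$ on some class.
Thus, $r$ is not constant, and $\mathbf Mr^{-1/2}<1$ by the Cauchy--Schwarz
inequality. This gives the lower bound.

Suppose next that $1,a,b$ are linearly independent. We show that the formula
holds with $\Sigma=3/\pi$. Since $(a_N,b_N)\to(a,b)$, we have
$d\asymp\|\tau\|^2\to\infty$. Also $d=N^{O(1)}$, because the relation is
proportional to the cross product of $(1,a_N,b_N)$ with a conjugate. For $e\mid d$,
the vectors with $e(v)=e$ lie in a lattice of index $e$. This lattice contains
$O(1+M^2/e)$ primitive vectors of length $\asymp M$. Each of them contributes
$\delta$ times
\[
O\big(|v|^{-1}|v^*|^{-1}\big)
=O\Big(\min\Big(\frac e{d^{1/2}M^2},\ N^{-2\eta}\Big)\Big).
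\]
Sum over $e$ and over dyadic $M$. Since $\delta\log N\ll1$, the total is at most
$d^{\,o(1)}(d^{-1/2}+N^{-2\eta})$, which tends to $0$. \qed

\subsection{The limiting analytic function}

Let $G(w)=\int_0^\infty e^{-wx}\,dB(x)$, with $B$ a standard complex Brownian
motion. This is the Gaussian analytic function on $\Re w>0$ with covariance
$1/(w_1+\overline{w_2})$. The trigonometric polynomial $\Sigma(t)$ has a limiting
distribution as $T\to\infty$. Let $\Sigma_\infty$ have that distribution, and be
independent of $G$. Let $\vartheta$ be uniform on $[0,2\pi]$, and independent of
$t$.

\begin{thm}\label{gaussian}
Along every admissible sequence, $e^{i\vartheta}X_t$ converges in law to
$\Sigma_\infty^{1/2}\,G$, in the space of holomorphic functions on $\Re w>0$ with
the topology of locally uniform convergence.
\end{thm}

\proof Take $g_i,h_i\in C_c^\infty(0,\infty)$. By proposition \ref{compare},
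Wick's formula, and lemma \ref{covariance},
\[
\E\prod_{i\le k}D_t(g_i)\overline{D_t(h_i)}\ \longrightarrow\
\E\,\Sigma_\infty^k\cdot\sum_\pi\prod_{i\le k}\int g_i\,\overline{h_{\pi(i)}}\,.
\]
At first this holds along a subsequence of any given subsequence, and therefore
it holds along the whole sequence. Moments with unequal numbers of conjugated and
unconjugated factors vanish, once $e^{i\vartheta}$ is inserted. Since
$\Sigma_\infty$ is bounded, the limiting moments determine a law. So any finitely
many $e^{i\vartheta}D_t(g)$ converge jointly to the variables
$\Sigma_\infty^{1/2}\int g\,dB$.

Lemma \ref{short}(ii) now gives convergence of the finite-dimensional
distributions of $e^{i\vartheta}X_t$. By lemma \ref{firstmoment} and Cauchy's
formula, the supremum of $|X_t|$ on a compact set has bounded expectation.
Montel's theorem then gives tightness. \qed

\medskip
{\noindent\itshape Proof of theorem \ref{dpp}.\ \ } Since $\Sigma_\infty\ge c_0$,
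the limit is almost surely not identically zero. By Hurwitz's theorem, the zeros
of $X_t$ converge in law to those of $G$. Comparing covariances, $G$ has the law
of
\[
\frac{\sqrt2}{1+w}\,\sum_{n\ge0}\xi_n\Big(\frac{1-w}{1+w}\Big)^n
\]
with independent standard complex Gaussians $\xi_n$. By theorem 1 of \cite{PV},
the zeros of $\sum\xi_nx^n$ form the determinantal process on the unit disc with
the Bergman kernel $\pi^{-1}(1-x_1\overline{x_2})^{-2}$. Bergman kernels are
conformally covariant, and that of the half-plane is
$\pi^{-1}(w_1+\overline{w_2})^{-2}$. \qed

\section{Counting zeros}\label{counting}

By Littlewood's lemma, what we need is the limit of $\E\log|X_t(1)|$. The
difficulty is uniform integrability of the logarithm from below.

\subsection{Long runs of small values}

\begin{prop}\label{small}
For each integer $m\ge1$ there is $C_m$, depending only on $z$ and $m$, with the
following property. Along any admissible sequence, with any choice of
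$1\le H\le1/\delta$, we eventually have
\[
\Pr\Big(\sup_{|y|\le2H}|X_t(1+iy)|\le1/H\Big)\ \le\ C_mH^{-m}.
\]
\end{prop}

\proof It suffices to prove this along a subsequence of any given sequence, with
a constant that does not depend on the sequence. We may assume that $H$ exceeds a
large constant. Fix $g\ge0$ in $C_c^\infty(1,2)$ with $\int g^2=1$, and apply
lemma \ref{specialize} with $k=2m$. Let
\[
S(t)=\frac1H\int_0^H|D_{t+\delta y}(g)|^2\,dy=S_0(t)+S_1(t),
\]
where, on expanding the square, $S_0$ collects the terms $u\sim v$, and $S_1$ the
rest. Then $S_0$ is an average of $K_{t+\delta y}(g,g)$. So eventually
$S_0(t)\ge\frac34c_0$ for all $t$, by lemma \ref{covariance}.

The sum $S_1$ is real. By proposition \ref{compare}, we may insert the $\xi_v$ in
computing $\E S_1^{2m}$. The error is a negative power of $N$, which is
$o(H^{-m})$. For fixed $t$, the sum has become a polynomial of degree $2$ in
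Gaussian variables, so its $L^{2m}$ norm is bounded by a constant times its $L^2$
norm \cite[theorem 5.10]{Ja}. It has no diagonal terms, and equivalence classes
have at most two elements. So the square of its $L^2$ norm is
\[
\ll\ \delta^2\sum_{v,u}
\frac{g(\delta\log Q(v))^2\,g(\delta\log Q(u))^2}{Q(v)\,Q(u)}
\,\min\Big(1,\ \frac1{H\delta\,|\log(Q(v)/Q(u))|}\Big)^2 .
\]
This is $O(\delta+1/H)=O(1/H)$. Thus, $\E S_1^{2m}\ll H^{-m}$, and
\begin{equation}\label{Ssmall}
\Pr\big(S(t)\le c_0/2\big)\ll H^{-m}.
\end{equation}

On the event in the proposition, lemma \ref{short}(i) and the rapid decay of
$\widetilde g$ give, for $0\le y_0\le H$,
\[
D_{t+\delta y_0}(g)\ \ll\ \frac1H+
\int_{2H\le|y|\le T/(4\delta)}|X_t(1+iy)|\,\frac{dy}{|y|^{m+1}}\,.
\]
The integral has expectation $O(H^{-m})$. By Markov's inequality, outside a set
of probability $O(H^{-m})$ the event forces $S(t)\le c_0/2$. Now apply
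\eqref{Ssmall}. \qed

\subsection{The mean of the logarithm}

\begin{thm}\label{logmean}
Along every admissible sequence,
\[
\E\log|E_{\half+\delta+it}|=\half\log\frac1\delta+\ell+o(1),
\qquad\text{where}\quad\ell=\E\log\big|\Sigma_\infty^{1/2}G(1)\big| .
\]
\end{thm}

\proof Let $Q_0$ be the least value of $Q$ on $\cP$, and put
\[
F(s)=Q_0^{\,s-\half}\,\frac{s-1}s\,E_s,\qquad
U(t)=\log\big|\delta^{1/2}F(\tfrac12+\delta+it)\big|=U^+(t)-U^-(t).
\]
The function $F$ is holomorphic and of polynomial growth in $\Re s\ge\half$, and
$|F(s)|\gg1$ for $\Re s$ large. For $t\asymp T$ we have $U(t)=\log|X_t(1)|+o(1)$.
Let $P_r(t)=r/(\pi(r^2+t^2))$. Since $\log|F|$ is at most its Poisson integral,
\begin{equation}\label{poisson}
(P_r*U^-)(t_0)\ \le\ (P_r*U^+)(t_0)
+\log^-\big|\delta^{1/2}F(\tfrac12+\delta+r+it_0)\big| .
\end{equation}
Let $U^*=1+\sup_{0<r\le C}P_r*U^+$, with $C$ a large constant. By lemma
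\ref{firstmoment}, $U^+$ has bounded mean square on $[T/4,4T]$, and it is
$O(\log(2+|t|))$ everywhere. By the Hardy--Littlewood maximal inequality, $U^*$
has bounded mean square on $[T/2,3T]$.

Put $\delta_j=2^j\delta$, and let $J$ be the largest integer with
$J\delta_J\le1$. Then $J\asymp\log(1/\delta)$ and $\delta_J\asymp1/J$. For
$1\le j\le J$, the {\it intervals of level $j$} are the intervals
$[n\delta_j,(n+1)\delta_j)$ that meet $[T,2T+1]$. Call such an interval $I$
{\it bad} if
\[
\delta_j^{1/2}\,|E_{\half+\delta_j+it_0}|\le1/j
\quad\text{for all $t_0$ within $2j\delta_j$ of $I$,}
\]
and {\it good} otherwise. Let $\mathcal B_j$ be the union of the bad intervals of
level $j$. However $j\le J$ is chosen, the sequence $(T,\delta_j)$ is admissible,
and $j\le1/\delta_j$. So proposition \ref{small}, with $H=j$ and $m=12$, shows
that eventually
\begin{equation}\label{bad}
|\mathcal B_j|\ll Tj^{-12}\qquad(1\le j\le J).
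\end{equation}

For a good interval $I$ of level $j$, use \eqref{poisson} with
$r=\delta_j-\delta$, at a point $t_0$ that makes $I$ good. The last term is
$O(j)$. For $t\in I$ we have $P_r(t_0-t)\gg1/(j^2\delta_j)$, and
$P_r(t_0-\cdot)\ll j^2P_r(t-\cdot)$. Hence
\begin{equation}\label{good}
\int_IU^-\ \ll\ j^4\,|I|\,\inf_IU^* .
\end{equation}
For any interval $I\subset[T/2,3T]$ of length $1$, use \eqref{poisson} with $r$ a
large constant, to obtain
\begin{equation}\label{unit}
\int_IU^-\ \ll\ J\,\inf_IU^* .
\end{equation}

Fix $j_0$. A point of $\mathcal B_{j_0}$ lies either in $\mathcal B_J$, or in a
good interval of some level $j>j_0$ that contains a bad interval of level $j-1$.
For each $j$, the latter good intervals have total length at most
$2|\mathcal B_{j-1}|$. The set $\mathcal B_J$ is covered by
$|\mathcal B_J|/\delta_J\ll TJ^{-11}$ unit intervals. So \eqref{bad},
\eqref{good}, \eqref{unit} and the Cauchy--Schwarz inequality give
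\begin{equation}\label{tail}
\frac1T\int_{\mathcal B_{j_0}}U^-\ \ll\
\sum_{j>j_0}j^4\cdot j^{-6}+J\cdot J^{-11/2}\ \ll\ \frac1{j_0}\,.
\end{equation}

Now let $Y(t)=\delta^{-1}\int_t^{t+\delta}U$. The contribution of $U^+$ to $Y$ has
bounded mean square. By \eqref{good}, the contribution of $U^-$ outside
$\mathcal B_{j_0}$ has mean square $O_{j_0}(1)$. By \eqref{tail}, the remaining
contribution has mean $O(1/j_0)$. Since $j_0$ is arbitrary, $Y$ is uniformly
integrable along the sequence.

The functional $f\mapsto\int_0^1\log|f(1+iy)|\,dy$ is continuous at every
holomorphic $f$ that is not identically zero. The law of $G$ is invariant under
vertical translation. So theorem \ref{gaussian} gives $\E Y\to\ell$. Finally,
$\E Y-\E U$ involves only the two ends of $[T,2T]$, and is $O(T^{-1}\log^2T)$ by
\eqref{unit}. \qed

\subsection{Proofs of theorem \ref{count} and its corollaries}

Apply Littlewood's lemma \cite[9.9]{Ti} to $Z(s)$ and to $\zeta(2s)$. As usual,
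their arguments on the horizontal sides are $O(\log T)$, by Jensen's formula.
With $n_0$ the number of $v\in\cP$ with $Q(v)=Q_0$, this gives
\[
2\pi\int_{\half+\delta}^\infty\cN(\sigma,T)\,d\sigma
=T\,\E\log|E_{\half+\delta+it}|+T\log\big(Q_0^{\half+\delta}/n_0\big)+O(\log T).
\]
By theorem \ref{logmean}, there is a constant $\ell_1$, depending only on $z$,
such that along every admissible sequence
\begin{equation}\label{littlewood}
\int_{\half+\delta}^\infty\cN(\sigma,T)\,d\sigma
=\frac T{4\pi}\Big(\log\frac1\delta+\ell_1+o(1)\Big).
\end{equation}
Fix $\lambda>1$, and apply this with $\delta/\lambda$, $\delta$ and
$\lambda\delta$. Since $\cN$ decreases with $\sigma$, subtraction gives
\[
\frac{\log\lambda}{\lambda-1}+o(1)\ \le\
\frac{4\pi\delta}T\,\cN\Big(\half+\delta,T\Big)\ \le\
\frac{\log\lambda}{1-1/\lambda}+o(1).
\]
Letting $\lambda\to1$ proves theorem \ref{count}.

By the functional equation, the fraction in corollary \ref{fraction} is
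\[
\frac{2\,\cN(\half+A/\log T,\,T)}{\frac T\pi\log T+O(T)}\,.
\]
If the corollary failed for arbitrarily large $A$, we could choose for each such
$A$ an offending $T$ so large that the pairs $(T,A/\log T)$ form an admissible
sequence. This would contradict theorem \ref{count}.

By the same diagonal argument, there is a fixed $A$ such that
\eqref{littlewood} holds for $\delta=A/\log T$ and all large $T$, with $O(1)$ in
place of $o(1)$. The integral of $\cN(\sigma,T)$ over
$\half<\sigma<\half+A/\log T$ is $O(T)$. This proves corollary
\ref{distances}. \qed

\subsection{Remarks on what is not proved}

Nothing here applies at a Heegner point. There the form is rational, non-trivial
relations \eqref{relation} are abundant, and they are what produce the Euler
products. Nor do we treat the transcendental points that violate \eqref{dioph}.

Theorems \ref{count} and \ref{dpp} stop at the scale $1/\log T$, and do not
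determine the proportion of zeros {\it on} the critical line. If Gaussian
behavior persisted on the line, the Kac--Rice formula would make that proportion
$1/\sqrt3$. We have not proved this. It would require the distribution of sums of
length comparable to $T$, while proposition \ref{compare} reaches only length
$T^{o(1)}$.

\end{document}
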